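# Cook versus Karp for NP Problems under Standard Hypotheses

Claude

*Autonomous unpublished manuscript*

**Abstract**

NP-completeness can be defined by Turing (Cook) reductions or by many-one (Karp) reductions. Whether the two definitions agree has been asked since 1975, and the known separations rest on almost-everywhere hardness or on hypotheses about doubly and triply exponential time classes. Our main result is that two standard assumptions suffice: If EXP ≠ NEXP and subexponentially secure one-way functions exist, then some set is NP-complete under Turing reductions but not under many-one, or even truth-table, reductions. We also prove that the two reducibilities differ on NP unless the polynomial hierarchy collapses. Ladner, Lynch, and Selman conjectured that P ≠ NP already makes them differ on NP. We show that their conjecture fails relative to an oracle.

## 1 Introduction

Most evidence that a computational problem is hard takes the form of a reduction. Cook [Coo71] allowed a reduction to ask many questions, each depending on the earlier answers. Karp [Kar72] allowed one question, whose answer must be returned unchanged. Ladner, Lynch, and Selman [LLS75] separated these reducibilities in exponential time. They asked whether the two give different notions of NP-completeness, and they conjectured that P ≠ NP makes them differ somewhere within NP. Either separation would imply P ≠ NP, so the issue is which hypotheses yield them.

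For an example to keep in mind, picture a satisfiability tester behind a combination lock. A user submits a formula and a number. If the number is too low the device says "Yes," if it is too high the device says "No," and if it is exactly right the device says whether the formula is satisfiable. An adaptive user finds the combination by binary search. A nonadaptive user who wants the tester's help must know the combination already.

What should the combination be? We take our approach from Hemaspaandra, Hemaspaandra, and Menton [HHM12]. They build election systems around the "puzzles" of Borodin and Demers [BD76], which are certain to have solutions that are nonetheless hard to find. In their systems a successful attack obviously exists, but any algorithm that produces one gives away a solution to the puzzle. We put a reduction in the role of the attacker. A right combination obviously exists, but any reduction that writes it down gives away solutions to hard search problems. We prove the following.

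- If EXP ≠ NEXP and subexponentially secure one-way functions exist, then NP has a Turing-complete set that is not truth-table complete. The closest earlier result [GHP10] assumes subexponentially secure one-way permutations and $\mathrm{NEEE}\cap\mathrm{coNEEE}\not\subseteq\mathrm{EEE}/\log$, and it rules out only many-one completeness.

- The same conclusion follows from the single worst-case hypothesis $\mathrm{NE}\not\subseteq\mathrm{DTIME}(2^{2^n})$. We also separate Turing from many-one completeness under hypotheses that assume only superpolynomial hardness for NP.

- If the polynomial hierarchy does not collapse, then Turing and many-one reducibility differ on NP. Two queries are enough.

- Relative to an oracle, subexponentially secure one-way permutations exist and yet the two reducibilities coincide on NP. So the Ladner–Lynch–Selman conjecture has no relativizing proof, and no relativizing proof can remove "EXP ≠ NEXP" from our main result.

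## 2 Preliminaries

### Reductions and Circuits

We write $\leq^p_m$, $\leq^p_{tt}$, and $\leq^p_T$ for polynomial-time many-one, truth-table (nonadaptive), and Turing reducibility. A set is *nontrivial* if it is neither $\emptyset$ nor $\{0,1\}^*$. Strings of equal length are compared as binary numbers, and logarithms are to base 2. The classes E, NE, and BPE refer to time $2^{O(n)}$, and EXP and NEXP to time $2^{n^{O(1)}}$.

SAT denotes circuit satisfiability. We encode it so that appending zeros does not affect membership, no string in $0^*$ is a member, and an $m$-bit string describes a circuit with at most $m$ inputs.

The size of a circuit counts its gates and wires, including inputs, outputs, and constants. An *$X$-circuit* may also have gates for the oracle $X$. For large $s$ there are at most $2^{s^2}$ oracle circuits of size at most $s$.

### Puzzles

A *puzzle* is a polynomial-time predicate $V(1^n,w)$ that holds only when $|w|$ is at most some fixed polynomial in $n$. If $V(1^n,w)$ holds, then $w$ is a *solution at $n$*. An algorithm *solves* $V$ if on input $1^n$ it outputs a solution whenever one exists. We do not require that solutions exist or that they be unique.

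**Fact 2.1**

1. *If every puzzle can be solved in time $2^{(\log n)^{O(1)}}$, then* EXP = NEXP.
2. *If every puzzle can be solved in time $O(2^{\sqrt n})$, then $\mathrm{NE}\subseteq\mathrm{DTIME}(2^{2^n})$.*
3. *If every puzzle can be solved with probability at least $1/2$ in randomized polynomial time, then* NE ⊆ BPE.

This is the usual padding argument. Given a nondeterministic machine running in time $2^{O(\ell^c)}$, represent an $\ell$-bit input $x$ by $n=2^{\ell^c}+x$, and let the solutions at $n$ be the accepting paths on $x$. For NE take $c=1$.

### Hardness Hypotheses

A polynomial-time function is a *subexponentially secure one-way function* if, for some $\epsilon>0$ and all large $n$, no circuit of size at most $2^{n^\epsilon}$ inverts it with probability above $2^{-n^\epsilon}$ on the image of a random $n$-bit string. Our main result needs only a consequence of this, which is the first notion below.

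**Definition 2.2**

(a) *NP is* subexponentially hard on average *if there are $L\in\mathrm{NP}$ and $\epsilon>0$ such that the following holds for all large $n$. Every circuit of size at most $2^{n^\epsilon}$ that, on each $n$-bit input, either decides $L$ correctly or outputs "?" must output "?" on at least a $1/n$ fraction of the inputs.*

(b) *NP is* hard to refute on average *if there is an $L\in\mathrm{NP}$, with at most $2^n/n^2$ members of each large length $n$, such that the following holds for each $c$ and all large $n$. No nondeterministic circuit of size at most $n^c$ accepts at least half of $\{0,1\}^n$ while accepting no member of $L$.*

Hypotheses of type (b) were put forward by Rudich [Rud97]. We use two known theorems.

**Theorem 2.3 ([HILL99])** *If subexponentially secure one-way functions exist, then for some $\epsilon>0$ there is a polynomial-time generator from $\lfloor n/2\rfloor$ bits to $n$ bits whose output, for all large $n$, no circuit of size at most $2^{n^\epsilon}$ distinguishes from uniform with advantage above $1/2$.*

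The range of this generator satisfies Definition 2.2(a). Indeed, an errorless circuit with fewer than $2^n/n$ question marks would say "No" to more than half of all strings and to nothing in the range.

**Theorem 2.4 ([NW94, BFNW93, IW97])** *Suppose that for some $\epsilon>0$ a set in* E *needs circuits of size $2^{n^\epsilon}$ at all large lengths. Then from $1^s$ one can list, in time $2^{(\log s)^{O(1)}}$, strings of length $s$ with the following property. Every circuit of size at most $s$ that accepts more than a $1/s$ fraction of its inputs accepts a prefix of some listed string.*

The hypothesis of Theorem 2.4 follows from Definition 2.2(a). If the hard set $L$ is in $\mathrm{DTIME}(2^{n^c})$, use the set of strings $z$ whose first $\lfloor|z|^{1/c}\rfloor$ bits form a member of $L$.

## 3 Results

We want to know when

(a) some $\leq^p_T$-complete set for NP is nontrivial and not $\leq^p_m$-complete, and when

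(b) some nontrivial $A,B\in\mathrm{NP}$ satisfy $A\leq^p_T B$ and $A\not\leq^p_m B$.

Clearly (a) implies (b). Table 1 lists our answers. Sections 3.1 and 3.2 state the theorems and describe the ideas behind them, and Section 4 contains the proofs.

| Hypothesis | Consequence |
| --- | --- |
| EXP ≠ NEXP, and subexponentially secure one-way functions exist | (a), even against $\leq^p_{tt}$ |
| $\mathrm{NE}\not\subseteq\mathrm{DTIME}(2^{2^n})$ | (a), even against $\leq^p_{tt}$ |
| NE ⊄ BPE, and NP is hard to refute on average | (a) |
| NP ⊄ coNP/poly | (b), with two queries |
| Subexponentially secure one-way permutations exist | relative to an oracle, neither (a) nor (b) |

Table 1: **Hypotheses and what they yield.**

### 3.1 Cases When Cook Reductions Are Stronger than Karp Reductions

One explicit family of sets gives all our separations of completeness notions.

**Theorem 3.1** *There are sets $G_1,G_2,\ldots$, each $\leq^p_T$-complete for* NP*, with the following properties.*

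1. *If* EXP ≠ NEXP *and* NP *is subexponentially hard on average, then no $G_d$ is $\leq^p_{tt}$-complete for* NP.
2. *If for some $\epsilon>0$ some puzzle cannot be solved in time $O(2^{n^\epsilon})$, then only finitely many $G_d$ are $\leq^p_{tt}$-complete for* NP.
3. *If* NE ⊄ BPE *and* NP *is hard to refute on average, then no $G_d$ is $\leq^p_m$-complete for* NP.

With Theorem 2.3 and Fact 2.1, this gives the result stated in the abstract.

**Corollary 3.2** *If* EXP ≠ NEXP *and subexponentially secure one-way functions exist, or if $\mathrm{NE}\not\subseteq\mathrm{DTIME}(2^{2^n})$, then some set is $\leq^p_T$-complete but not $\leq^p_{tt}$-complete for* NP.

Here is the idea for part 1. The set $G_d$ is the locked tester of the introduction. Its combination has a slot for every puzzle and every length. A slot holds the largest solution if there is one, and zero otherwise. The combination therefore always exists, whether or not the puzzles have solutions. An NP machine need not be able to recognize the combination. It only has to certify that a number is *at most* the combination, and it can do that by guessing solutions.

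Now run a nonadaptive reduction on a random instance of a problem that is hard on average. A circuit that has the combination as advice can answer every query bearing a wrong combination. It can also afford to answer every query about a short formula. Since the problem is hard, the reduction must fairly often ask about a long formula with the right combination. We can then read solutions off its queries, and derandomizing this process gives EXP = NEXP.

For (b), noncollapse of the polynomial hierarchy is enough. Recall that NP ⊆ coNP/poly collapses the hierarchy [Yap83].

**Theorem 3.3** *If* NP ⊄ coNP/poly*, then there is a nontrivial $B\in\mathrm{NP}$ such that $\{\langle x,y\rangle : x\in B\text{ or }y\in B\}\not\leq^p_m B$.*

### 3.2 A Case Where Cook and Karp Reductions Coincide

In the next theorem all machines, circuits, and reductions have access to the oracle.

**Theorem 3.4** *There is an oracle relative to which both of the following hold.*

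1. *A subexponentially secure one-way permutation exists.*
2. *For every nontrivial $B\in\mathrm{NP}$ and every set $A$, if $A\leq^p_T B$ then $A\leq^p_m B$.*

The bits of the permutation's inverse form a set in $(\mathrm{NP}\cap\mathrm{coNP})-\mathrm{P}$, so we obtain the following.

**Corollary 3.5** *Relative to an oracle,* P ≠ NP ∩ coNP *and both (a) and (b) fail. In particular, the Ladner–Lynch–Selman conjecture fails there.*

The oracle simply contains tables of the required many-one reductions. The danger is that these tables might help invert the permutation. So we fill them with random members and nonmembers of $B$, drawn from two distributions that are as hard to tell apart as possible. A circuit too small to tell them apart gains almost nothing from the table. A circuit large enough to tell them apart could, with polynomial overhead, decide $B$ and imitate the table on its own.

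## 4 Proofs

Each proof, or major part of a proof, has its own subsection and begins with a few words on its method.

### 4.1 Proofs for Section 3.1

#### 4.1.1 Theorem 3.1, the Sets and Their Turing Completeness

We first build the combination and then the lock.

Identify the positive integers $j$ with the triples $(e,n,k)$ of natural numbers by iterated Cantor pairing. Thus $j$ is at least as large as each component and is polynomially bounded in them. *Slot $j$* has $j+1$ bits. A content for slot $j=(e,n,k)$ is *legal* if it is $0^{j+1}$, or if it is $0^{j-|w|}1w$ and the $e$th deterministic machine accepts $(1^n,w)$ within $j$ steps. Legality can be tested in time polynomial in $j$.

Let $W_m$ be the set of concatenations of legal contents for slots $1,\ldots,m$, and let $r_m=\max W_m$. Since $W_m$ is a product set, each slot of $r_m$ holds its largest legal content. Hence all the $r_m$ are prefixes of one infinite sequence $r$, and $|r_m|=m(m+3)/2$.

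Let $V$ be a puzzle. Suppose that machine $e$ decides $V$, and that the polynomial $p(n)$ bounds both the length of solutions at $n$ and the time needed to accept them. Put $j(n)=(e,n,p(n))$. Then $n\le j(n)\le n^{O(1)}$ for $n\geq2$, and:

> (∗) Every nonzero legal content for slot $j(n)$ gives a solution at $n$. If $V$ has a solution at $n$, then slot $j(n)$ of $r$ is nonzero.

Fix $d\ge1$. A query $\langle v,x\rangle$ is *well formed* if $x$ is nonempty and $|v|=|r_m|$, where $m=|x|^d$. It is *exact* if moreover $v=r_m$. Define

$$G_d=\{\langle v,x\rangle\text{ well formed} : v<r_m,\text{ or }v=r_m\text{ and }x\in\mathrm{SAT}\}.$$

**Proof of Theorem 3.1, Turing completeness.** To see that $G_d\in\mathrm{NP}$, guess $v'\in W_m$. Accept if $v'>v$, or if $v'=v$ and a guessed assignment satisfies $x$. As every $v'\in W_m$ is at most $r_m$, and $r_m$ itself can be guessed, this accepts exactly $G_d$.

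Now let a nonempty $x$ be given, and let $m=|x|^d$. A well-formed query $\langle v,0^{|x|}\rangle$ is in $G_d$ exactly when $v<r_m$. So binary search finds $r_m$ in polynomial time. Finally, $x\in\mathrm{SAT}$ exactly when $\langle r_m,x\rangle\in G_d$. ❑

In the next three proofs we assume that $G_d$ is complete under the weaker reducibility, fix a puzzle $V$, and solve it. We write $j$ for $j(n)$. We may assume that $n$ is large and that $V$ has a solution at $n$, since the algorithms can be clocked and patched at finitely many lengths.

#### 4.1.2 Theorem 3.1, Average-Case Hardness Case

This proof follows the outline in Section 3.1.

**Proof of Theorem 3.1, part 1.** Let $L$ and $\epsilon$ be as in Definition 2.2(a), and suppose that $L\leq^p_{tt}G_d$. Let $N=j^c$, where $c$ is an integer with $c\epsilon\ge2$. Call $z\in\{0,1\}^N$ *revealing* if the reduction on input $z$ asks an exact query $\langle v,x\rangle$ with $|x|\ge j$.

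Consider a circuit that stores a prefix of $r$ as long as the reduction's longest query, together with the table of SAT on strings shorter than $j$. On input $z$ it computes the reduction's queries. If $z$ is revealing, it outputs "?". Otherwise every query is ill formed, inexact, or about a string shorter than $j$. The circuit can answer all of these, and so it decides whether $z\in L$.

This circuit never errs, and its size is $2^jN^{O(1)}\le2^{j^2}\le2^{N^\epsilon}$. Therefore at least a $1/N$ fraction of the strings $z$ are revealing.

Let $T(z)$ be the test that accepts if some query $\langle v,x\rangle$ asked on input $z$ has a nonzero legal content in slot $j$ of $v$. By (∗), $T$ accepts every revealing $z$. It runs in time polynomial in $n$ and has circuits of size at most $s(n)$, for some polynomial $s(n)>N$. By Theorem 2.4 we can find an accepted $z$, and hence a solution at $n$, in time $2^{(\log n)^{O(1)}}$.

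Since $V$ was arbitrary, Fact 2.1 gives EXP = NEXP. ❑

#### 4.1.3 Theorem 3.1, Worst-Case Hardness Case

Here we have no supply of hard instances, so we apply the reduction to questions about the puzzle itself. Either it reveals a solution, or it narrows the possible answers to a short list. We then use such lists to shrink the search space, adapting a technique of Jenner and Torán [JT95] for reducing nondeterminism.

**Proof of Theorem 3.1, part 2.** Suppose that $\mathrm{SAT}\leq^p_{tt}G_d$, and put $t=\lceil j^{1/d}\rceil$. We will solve $V$ in time $2^{O(t^3)}$. As $j(n)$ is polynomially bounded and does not depend on $d$, this is $O(2^{n^\epsilon})$ once $d$ is large, which proves part 2. Call a string *winning* if it is a nonzero legal content for slot $j$.

*Claim 1. Given* SAT *instances of total length at most $\sigma$, where $\sigma\ge2^t$, we can in time $\sigma^{O(1)}$ output either a winning string or a list of bit vectors that includes the vector of correct answers.*

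Compute all the queries that the reduction asks on these instances. Ill-formed queries have answer "No." For each well-formed $\langle v,x\rangle$ with $|x|\ge t$, inspect slot $j$ of $v$, and output it if it is winning. If none is, then by (∗) none of these queries is exact. For each well-formed query with $|x|<t$, decide whether $x\in\mathrm{SAT}$ by brute force.

Each well-formed query is now known to be equivalent to a comparison. The comparison is $v\le r_m$ if $x$ is short and satisfiable, and it is $v+1\le r_m$ otherwise. Let $\Lambda$ be the greatest length of any of the strings $v$, and let $\rho$ be the number formed by the first $\Lambda$ bits of $r$. For an integer $h$, we have $h\le r_m$ exactly when $h\,2^{\Lambda-|r_m|}\le\rho$.

So every query compares a known integer with the same unknown $\rho$. If there are $Q$ queries, sorting these integers leaves at most $Q+1$ possible patterns of answers. Evaluating the reduction on each pattern gives the list. This proves Claim 1.

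An input to a circuit is *good* if the circuit's output on it is winning. A *source* is a circuit that has a good input.

*Claim 2. For each constant $a$ there is a constant $a'$ such that, for large $n$, a source with $k$ inputs and size at most $2^{at}$ can be transformed in time $2^{a't}$ into a source with at most $k/\sqrt t+t^3$ inputs and size at most $2^{a't}$.*

We describe a nondeterministic procedure that repeatedly modifies the given circuit. While at least $t^3$ inputs remain, it splits the first $t^3$ of them into $t^2$ blocks of $t$ bits. Let $S_i\subseteq\{0,1\}^t$ be the set of values that block $i$ takes on good inputs. Each question "is $u\in S_i$?" is a SAT instance.

The procedure applies Claim 1 to all $t^22^t$ of these questions. If it gets a winning string, it outputs that string and halts. Otherwise it gets $2^{O(t)}$ candidates for $(S_1,\ldots,S_{t^2})$, one of which is correct.

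Call a subset of $\{0,1\}^t$ *dense* if it has more than $2^{t-1}$ elements. In any nonempty family of dense sets, some point lies in more than half of the sets. So the procedure can greedily find a set $H$ of $O(t)$ points that meets every dense set occurring in any candidate. It then guesses which of two moves to make.

- Guess a block $i$ and a point $u\in H$, and fix block $i$ to $u$. This uses $O(\log t)$ guessed bits and removes $t$ inputs.
- Guess a candidate $(S'_1,\ldots,S'_{t^2})$, and abort if any $S'_i$ is empty or dense. Replace each block $i$ by $t-1$ new inputs feeding a lookup table whose range is $S'_i$. This uses $O(t)$ guessed bits and removes $t^2$ inputs.

When fewer than $t^3$ inputs remain, the procedure guesses them and outputs the circuit's value.

Suppose that the current circuit is a source, so that every $S_i$ is nonempty. If some $S_i$ is dense, then a move of the first kind preserves a good input. If none is, then the second move with the correct candidate does. Thus some path of the procedure outputs a winning string.

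For large $n$, each move guesses at most $1/\sqrt t$ bits per input removed. So each path guesses at most $k/\sqrt t+t^3$ bits. There are at most $k\le2^{at}$ moves, and each adds only $2^tt^{O(1)}$ to the circuit's size. So every path takes time $2^{O(t)}$. Convert the procedure into a circuit whose inputs are the guessed bits, with aborted paths giving zero. This proves Claim 2.

The identity circuit on $j+1\le2t^d$ bits is a source. Apply Claim 2 to it $2d$ times, which is a constant number of times. The result is a source of size $2^{O(t)}$ whose number of inputs is at most

$$\frac{2t^d}{t^d}+t^3\left(1+t^{-1/2}+t^{-1}+\cdots\right)\le3t^3.$$

Trying all its inputs finds a winning string in time $2^{O(t^3)}$. ❑

#### 4.1.4 Theorem 3.1, Hard Refutation Case

With only superpolynomial hardness, we cannot afford a table of short formulas. We use the counting idea of Fortnow and Santhanam [FS11] in its place.

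**Proof of Theorem 3.1, part 3.** Let $L$ be as in Definition 2.2(b). Let $L'\in\mathrm{NP}$ be the set of tuples having at least one component in $L$, and suppose that $f$ many-one reduces $L'$ to $G_d$. Consider tuples of $2j$ strings, each of length $j$. A random such tuple lies outside $L'$ with probability at least $1-2/j\ge3/4$.

Call a tuple *revealing* if $f$ maps it to an exact query $\langle v,x\rangle$ with $|x|\ge j$. Give it the label $x$ if $f$ maps it to an exact query $\langle v,x\rangle$ with $|x|<j$. Give it the label $\bot$ if its image is ill formed or has $v>r_m$. There are at most $2^j$ labels, and every nonrevealing tuple outside $L'$ has one. Tuples with the same label agree on membership in $L'$.

Suppose that fewer than half of the tuples are revealing. Then some label is carried by at least a $2^{-j-2}$ fraction of the tuples, all of them outside $L'$. Let $Z$ be the set of strings that occur in tuples with this label. Then $Z\cap L=\emptyset$. Also $(|Z|/2^j)^{2j}\ge2^{-j-2}$, so $Z$ contains at least half of $\{0,1\}^j$.

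A nondeterministic circuit of size $j^{O(1)}$ accepts $Z$. It stores the label and a prefix of $r$, guesses a tuple containing its input, and checks that tuple's label. This contradicts the choice of $L$.

So at least half of the tuples are revealing. By (∗), applying $f$ to a random tuple solves $V$ with probability at least $1/2$. Fact 2.1 now gives NE ⊆ BPE. ❑

#### 4.1.5 Theorem 3.3

We keep SAT only at widely separated lengths, in the spirit of Ladner [Lad75]. The gaps grow fast enough that a many-one reduction cannot reach the next length, so it must compress. They grow slowly enough that the remaining set is still hard. The compression is then excluded by the argument of [FS11].

**Proof of Theorem 3.3.** Let $\nu(n)$ be the least size of a nondeterministic circuit accepting $\{0,1\}^n-\mathrm{SAT}$. This function is computable, is nondecreasing by padding, and by hypothesis is not polynomially bounded. Let $n_0=2$, and let $n_k$ be the least $n>n_{k-1}$ with $\nu(n)>n^{k^2}$.

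Fix a machine that prints $n_1,n_2,\ldots$ in unary, and let $\kappa(m)$ be the number of terms it completes in $m$ steps. Then $\kappa$ is nondecreasing, unbounded, and computable in time polynomial in $m$. Moreover $\kappa(n_k)\le k$. Define

$$m_1=2,\qquad m_{i+1}=m_i^{\kappa(m_i)+2},\qquad M=\{m_1,m_2,\ldots\}.$$

The set $B=\{x\in\mathrm{SAT}:|x|\in M\}$ is nontrivial and is in NP.

Suppose that a polynomial-time $f$ satisfies $f(\langle x,y\rangle)\in B\iff(x\in B\text{ or }y\in B)$. Let $m\in M$ be large and let $x,y\in\{0,1\}^m$. Since $\kappa$ tends to infinity, $f(\langle x,y\rangle)$ is shorter than the next element of $M$. If its length is in $M$, pad it with zeros to length $m$. Otherwise replace it by $0^m$. The resulting $m$-bit string is in SAT exactly when $x$ or $y$ is. Iterating this operation gives a polynomial-time map $g$ from $m$-tuples of $m$-bit strings to $m$-bit strings, whose value is in SAT exactly when some component is.

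Say that $z$ *covers* $x$ if $x$ occurs in a tuple that $g$ maps to $z$. Let $U$ be a nonempty subset of $\{0,1\}^m-\mathrm{SAT}$. Some $z\notin\mathrm{SAT}$ has at least $|U|^m/2^m$ preimages in $U^m$, and so it covers at least $|U|/2$ members of $U$. Repeating this on the uncovered strings, we find at most $m+1$ nonmembers of SAT that together cover all of $\{0,1\}^m-\mathrm{SAT}$. They cover no member of SAT. A nondeterministic circuit can store them and guess a tuple. Hence there is a constant $c$ such that $\nu(m)\le m^c$ for all $m\in M$.

Given $k\geq1$, choose $i$ with $m_i<n_k\le m_{i+1}$. Then $m_{i+1}\le n_k^{k+2}$, and so

$$n_k^{k^2}<\nu(n_k)\le\nu(m_{i+1})\le n_k^{c(k+2)}.$$

This is false for large $k$. ❑

### 4.2 Proofs for Section 3.2

We choose a permutation, show that adding one reduction table costs only a polynomial loss in its security, and then add all the tables.

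For a length-preserving permutation $\pi$, let $R=\{0\langle x,i\rangle:\text{bit }i\text{ of }\pi(x)\text{ is }1\}$. Every oracle below consists of $R$ together with some strings that begin with 1. Such an oracle $X$ is *$(n,s)$-secure* if each $X$-circuit of size at most $s$ inverts $\pi$ on at most a $1/s$ fraction of $\{0,1\}^n$. Security is preserved when $s$ decreases.

#### 4.2.1 Theorem 3.4, Choosing the Permutation

Circuits may depend on the oracle, so we need probability bounds that survive a union bound over all circuits. The following standard moment argument supplies them (compare [IK10, CGLQ20]).

**Lemma 4.1** *Let $F$ be a random finite table. Let a deterministic test, on a random input $y$ independent of $F$, adaptively read at most $q$ entries of $F$. Let $\mu(F)$ be its acceptance probability over $y$. Suppose that $\mathbb E[\mu(F)\mid F\text{ extends }\tau]\le\eta$ for every assignment $\tau$, of positive probability, to at most $kq$ entries. Then $\Pr[\mu(F)>2\eta]\le2^{-k}$.*

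**Proof.** Run the test on $k$ independent inputs with the same $F$. Conditioning on the inputs and transcripts of the earlier runs amounts to conditioning on an assignment to at most $kq$ entries. So each run accepts with conditional probability at most $\eta$. Thus $\mathbb E[\mu(F)^k]\le\eta^k$, and Markov's inequality applies. ❑

The next lemma is essentially due to Gennaro and Trevisan [GT00].

**Lemma 4.2** *For some $\pi$, the oracle $R$ is $(n,\lfloor2^{n/6}\rfloor)$-secure for all large $n$.*

**Proof.** Choose $\pi$ uniformly and independently at each length. Fix a large $n$, the values of $\pi$ at other lengths, and a circuit of size at most $s=\lfloor2^{n/6}\rfloor$. Running the circuit on $y$ and checking its output reads at most $s+1$ values of $\pi$ at length $n$.

Condition on at most $P=s^3(s+1)$ such values. The circuit succeeds only if $y$ is among them or a newly read value equals $y$. This has probability at most

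$$\frac{P}{2^n}+\frac{s+1}{2^n-P-s}\le\frac1{2s}.$$

By Lemma 4.1 with $k=s^3$ and a union bound, security fails at length $n$ with probability at most $2^{s^2-s^3}$. These probabilities have a finite sum, so almost surely security fails at only finitely many lengths. ❑

We fix such a $\pi$ from now on.

#### 4.2.2 Theorem 3.4, Adding One Table

Let $F:\{0,1\}^a\to\{0,1\}^b$, and let $p>a+b$. Suppose that $X$ has no string of length $p$ beginning with 1. We write $X+F$ for the oracle obtained by adding the strings $1xe_i0^{p-1-a-b}$ for which bit $i$ of $F(x)$ is 1. Here $e_i$ is the $i$th unit vector of length $b$. A query to $X+F$ reads at most one entry of $F$.

**Lemma 4.3** *There are absolute integer constants $c\ge2$ and $p_0$ with the following property. Let $X,a,b,p$ be as above, with $p\ge p_0$. Let $\beta:\{0,1\}^b\to\{0,1\}$ be nonconstant. Let $\alpha:\{0,1\}^a\to\{0,1\}$ be computed by a circuit of size at most $p$ with gates for $X$ and $\beta$. Then there is a table $F$ such that*

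1. *$\beta(F(x))=\alpha(x)$ for all $x$, and*
2. *for all $n$ and all integers $s\ge p$, if $X$ is $(n,s^c)$-secure then $X+F$ is $(n,s)$-secure.*

**Proof.** For a positive integer $u$, a *$u$-pair* consists of distributions $D_0$ on $\beta^{-1}(0)$ and $D_1$ on $\beta^{-1}(1)$ such that every one-output $X$-circuit $C$ of size at most $u$ satisfies

$$\mathbb E_{z\sim D_1}C(z)-\mathbb E_{z\sim D_0}C(z)\le1/u.$$

A 1-pair exists trivially. No $u$-pair exists once $u\ge2$ is at least the circuit size of $\beta$. Let $u$ be the largest integer for which a $u$-pair exists, and fix such a pair $(D_0,D_1)$.

There is no $(u+1)$-pair. So by the minimax theorem there is a distribution on $X$-circuits $C$ of size at most $u+1$ such that

$$\mathbb E_C[C(z_1)-C(z_0)]>1/(u+1)\quad\text{whenever }\beta(z_1)=1\text{ and }\beta(z_0)=0.$$

By Hoeffding's inequality and a union bound over $\{0,1\}^b$, some sample of $O(bu^2)$ of these circuits estimates $\mathbb E_C\,C(z)$ to within $1/(3(u+1))$ for every $z$. Comparing this estimate with a fixed threshold computes $\beta$. Consequently:

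> (†) The functions $\beta$ and $\alpha$ have $X$-circuits of size $(pu)^{O(1)}$, with an absolute exponent.

Draw the entries $F(x)$ independently, each from $D_{\alpha(x)}$. Property 1 always holds. For property 2, fix $s\ge p$ and an oracle circuit $C$ of size at most $s$ with $n$ inputs, where $X$ is $(n,s^c)$-secure. Fix also an assignment $\tau$, of positive probability, to at most $s^4$ entries. Let $\gamma$ be the probability that $C^{X+F}$ inverts $\pi$ on a random $y$, conditioned on $F$ extending $\tau$. We claim that $\gamma\le1/(2s)$.

We simulate $C$ gate by gate without $F$. The simulator stores $\tau$ and remembers the entries it has already supplied. Each time a new entry is needed, it takes a fresh sample from a supply given to it as extra input. At most $s$ new entries are needed. Choose an absolute constant $c_1\ge3$ so that this bookkeeping, together with a check of the final output, is done by an $X$-circuit of size at most $s^{c_1}$. There are two cases.

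*Case $u<s^{c_1}$.* Give the simulator $s$ samples from each of $D_0$ and $D_1$. For a new entry $x$, it computes $\alpha(x)$ by (†) and uses a fresh sample from $D_{\alpha(x)}$. This simulation is perfect and has size $s^{O(1)}$.

*Case $u\ge s^{c_1}$.* The simulator uses $D_0$ for every new entry. To bound the loss, define experiment $i$, for $0\le i\le s$, to draw the first $i$ new entries from their correct distributions and all later ones from $D_0$.

Compare experiments $i$ and $i-1$ after fixing $y$, the first $i-1$ new entries, and the samples to be used after the $i$th. The position $x$ of the $i$th new entry, if there is one, is now determined. The experiments differ only if $\alpha(x)=1$. In that case success is a function of the $i$th sample, computed by an $X$-circuit of size at most $s^{c_1}\le u$. Replacing $D_1$ by $D_0$ therefore lowers its probability by at most $1/u$. The total loss is at most $s/u\le1/(4s)$.

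In both cases we can fix the samples by averaging. For a suitable absolute $c$, this gives an $X$-circuit of size at most $s^c$ that inverts $\pi$ with probability at least $\gamma-1/(4s)$. Hence $\gamma\le s^{-c}+1/(4s)\le1/(2s)$, as claimed.

By Lemma 4.1 with $q=s$ and $k=s^3$, the probability that $C^{X+F}$ inverts $\pi$ on more than a $1/s$ fraction of inputs is at most $2^{-s^3}$. Each circuit determines its own $n$. So property 2 fails with probability at most $\sum_{s\ge p}2^{s^2-s^3}<1$. ❑

#### 4.2.3 Theorem 3.4, Adding All the Tables

A polynomial-time reduction may use a table that is polynomially too large. We can therefore space the tables so that a circuit of size $s$ sees at most $\log\log s$ of them. The polynomial losses then compound to a quasipolynomial loss.

**Proof of Theorem 3.4.** A *requirement* consists of a nondeterministic oracle machine $N$ and a deterministic machine $M$ with two oracles, both clocked to run in time $n^e+e$ for some $e\geq1$. Enumerate the requirements as $Q_0,Q_1,\ldots$. Stage $\ell\ge1$ uses the length $p_\ell=2^{2^\ell}$. It serves $Q_i$, where $2^i$ is the largest power of two dividing $\ell$.

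We encode a string $x$ shorter than $a$ by the $a$-bit string $x10\cdots0$, and we let $0^a$ also represent the empty string. For each requirement choose a constant $g$ so large that, for all large $p$, the numbers $a=\lfloor p^{1/g}\rfloor$ and $b=a^e+e+1$ satisfy the following.

- We have $a+b<p$ and $b^e+e<p$.
- On inputs shorter than $a$, the machine $M$ is simulated by a circuit of size at most $p$ with gates for its two oracles, where queries to the second oracle are encoded in $b$ bits.

Start with $O_0=R$. At stage $\ell$, put $X=O_{\ell-1}$ and $p=p_\ell$, and let $B'=L(N^X)$. Let $\beta$ be the characteristic function of $B'$ on encoded strings shorter than $b$. Let $\alpha$ be that of $L(M^{X,B'})$ on encoded strings shorter than $a$. If $p\ge p_0$, the conditions above hold, and $\beta$ is nonconstant, let $O_\ell=X+F$ with $F$ from Lemma 4.3. Otherwise let $O_\ell=X$. Finally, let $O=\bigcup_\ell O_\ell$.

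We first verify part 2. Let $B=L(N^O)$ be nontrivial and let $A=L(M^{O,B})$, where $(N,M)$ is $Q_i$. The oracles $O$ and $O_{\ell-1}$ agree on strings shorter than $p_\ell$. So at each sufficiently late stage serving $Q_i$, the functions $\beta$ and $\alpha$ describe $B$ and $A$ correctly, $\beta$ is nonconstant, and a table is added.

On input $x$, our many-one reduction finds the first such stage with $a>|x|$, reads the table entry for $x$, and decodes it. Consecutive stages serving $Q_i$ are $2^{i+1}$ apart, so the length $p_\ell$ at each is a fixed power of the length at the previous one. The length used is therefore polynomial in $|x|$. By property 1 of Lemma 4.3, the reduction is correct.

We now verify part 1. Clearly $\pi$ is computable in polynomial time relative to $O$. Let $\epsilon=1/(2+2\log c)$, let $n$ be large, and let $s=\lceil2^{n^\epsilon}\rceil$ and $h=\lfloor\log\log s\rfloor$. A circuit of size at most $s$ cannot ask a query of length $p_{h+1}$ or more, so it behaves identically with $O$ and $O_h$. Also

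$$\log\left(s^{c^h}\right)\le(\log s)^{1+\log c}=O(\sqrt n).$$

By Lemma 4.2, $O_0$ is $(n,s^{c^h})$-secure. For $1\leq\ell\le h$ we have $s^{c^{h-\ell}}\ge s\ge p_\ell$. So Lemma 4.3 shows inductively that $O_\ell$ is $(n,s^{c^{h-\ell}})$-secure. Hence $O$ is $(n,s)$-secure. ❑

## 5 Related Work

Lutz and Mayordomo [LM96] gave the first conditional separation of Cook from Karp completeness, assuming that NP does not have p-measure zero. They noted that the separation was not known to follow from traditional hypotheses. Later separations used genericity [AB00], machines whose accepting paths on $0^*$ are almost always hard to find [PS02], bi-immunity [PS04], and partial bi-immunity [HPV08]. Several of these papers also separate bounded-query reducibilities on complete sets, which we do not.

The two results closest to Theorem 3.1 are those that avoid almost-everywhere hard languages. Gu, Hitchcock, and Pavan [GHP10] use the two hypotheses quoted in the introduction. Their triple-exponential hypothesis implies EXP ≠ NEXP by padding. So part 1 weakens both of their hypotheses and strengthens their conclusion.

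Mandal, Pavan, and Venugopalan [MPV14] assume a nondeterministic machine that accepts every input in time $O(T)$, where $T=2^{2^{n^c}}$, and whose accepting paths cannot be found in probabilistic time $O(2^{T^\delta})$ for some $\delta>0$. Padding turns such a machine into a puzzle satisfying part 2. Our hypothesis does not require totality, hardness against randomized algorithms, or hardness on such a thin set of lengths. Our conclusion also covers truth-table reductions, where theirs covers many-one reductions. The hypothesis of part 2 follows as well from the measure hypothesis, through the NP-machine hypothesis [HP08], and from the existence of a $\mathrm{DTIME}(2^{n^\epsilon})$-bi-immune set in NP.

The sets $G_d$ have several ancestors. The plan of making every successful action disclose a puzzle's solution comes from [HHM12]. Attaching a hard-to-find accepting path to each formula is due to Pavan and Selman [PS02]. The use of left cuts to separate reducibilities goes back to Selman [Sel79]. A one-bit version of our lock, which takes the OR or the AND of SAT with a hard bit, appears for example in [HS18]. Our step is to put SAT at the boundary of a left cut whose endpoint solves all puzzles. The combination then need not be verifiable, and this is what lets plain class separations replace hypotheses about total search problems.

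For question (b), Selman [Sel79] proved that E ≠ NE suffices. Tsukiji and Aida [TA] proved an analogue of the Ladner–Lynch–Selman conjecture for distributional problems. We know of no earlier derivation of (b) from noncollapse of the polynomial hierarchy, and of no earlier oracle refuting the conjecture. The covering argument of [FS11] was previously applied to length-increasing reductions in [GHP10].

Our oracle construction uses familiar tools. The minimax step follows [LY94, Imp95]. Fixing a few table entries to cope with nonuniformity is the idea of presampling [Unr07]. The view of a powerful oracle as harmless because it can be imitated is borrowed from simulatable attacks in cryptography [GW11, Wic13].

Finally, the recently announced refutations of the Exponential Time Hypothesis (see [SS26]) give running times such as $2^{O(n/\sqrt{\log n})}$ for sparse 3-SAT. They do not contradict our hypotheses, which ask at most for hardness $2^{n^\epsilon}$ with some $\epsilon>0$.

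## 6 Conclusions

Cook and Karp completeness differ for NP if EXP ≠ NEXP and subexponentially secure one-way functions exist. The two reducibilities differ on NP if the polynomial hierarchy does not collapse. Neither conclusion follows by a relativizing proof from P ≠ NP, or even from the existence of subexponentially secure one-way permutations.

The unrelativized Ladner–Lynch–Selman conjecture remains open. By Theorem 3.3 and [Sel79], it can fail only if NP ⊆ coNP/poly and E = NE. We also leave open whether EXP ≠ NEXP alone separates the two notions of completeness.
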